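\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\Sif}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The quadratic sieve is optimal only in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when Selberg's quadratic sieve is optimal among all upper-bound sieves of the same level. This happens only in the case covered by the parity example: dimension $\kappa=1$ and sifting variable $s\le2$. For every other pair $(\kappa,s)$, its main term can be lowered by a positive proportion. As a consequence, the classical constant $2^kk!$ in the upper bound for prime $k$-tuples can be lowered for every $k\ge2$, and the Diamond--Halberstam--Richert sieve does not attain the sifting limit.
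\end{abstract}
\maketitle

\section{Introduction}

Let $\A=(a_n)_{n\ge1}$ be a finitely supported sequence of non-negative numbers, and let $P(z)=\prod_{p<z}p$. An upper-bound sieve of level $D$ estimates
\[
\Sif(\A,z)=\sum_{(n,P(z))=1}a_n\qquad\text{from the sums}\qquad \sum_{d\mid n}a_n=g(d)X+r_d\quad(d\le D).
\]
Here $X\ge0$ and $g$ is multiplicative. The problem has \emph{dimension} $\kappa>0$ if, for some $K\ge2$,
\begin{equation}\label{dim}
0\le g(p)\le1-\frac1K,\qquad \Big|\sum_{w\le p<w'}g(p)\log p-\kappa\log\frac{w'}w\Big|\le K\quad(2\le w\le w').
\end{equation}
We put
\[
s=\frac{\log D}{\log z},\qquad V(z)=\prod_{p<z}(1-g(p)),\qquad R=\sum_{d\le D,\ d\mid P(z)}3^{\omega(d)}|r_d|.
\]

\subsection{Selberg's choice of weights}
Selberg \cite{Se47} majorized the sifted integers by a square $(\sum_{d\mid n}\lambda_d)^2$, with $\lambda_1=1$ and $d<\sqrt D$, and found the best $\lambda_d$. For fixed $s$ and $D\to\infty$, his choice gives \cite{AO}, \cite[Ch.~6]{HR}
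\begin{equation}\label{selberg}
\Sif(\A,z)\le\Big(\frac1{\sigma_\kappa(s)}+o(1)\Big)XV(z)+R,
\end{equation}
where $\sigma_\kappa$ is continuous and
\[
\sigma_\kappa(s)=\frac{(s/2e^\gamma)^\kappa}{\Gamma(\kappa+1)}\quad(0<s\le2),\qquad s\sigma_\kappa'(s)=\kappa\big(\sigma_\kappa(s)-\sigma_\kappa(s-2)\big)\quad(s>2).
\]

Much is known about optimality \emph{within} the class of squares. For instance, Carneiro, Chirre, Helfgott and Mej\'ia-Cordero \cite{CCHM} show that, in dimension one, the smoothing of Barban and Vehov is the best one up to second order. A more basic question is whether a square is the right majorant to begin with.

For $\kappa=1$ and $s\le2$ it is. Selberg's parity example, built from the integers with an odd number of prime factors, attains \eqref{selberg}; see \cite{Se91}. For $\kappa>1$ and small $s$, which is the range used to bound prime tuples, we know of neither an extremal example nor a better sieve in the literature.

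\subsection{Results}
We show that the parity example is the only case of optimality.

\begin{theorem}\label{main}
Let $\kappa>0$ and $s>0$, and exclude the case $\kappa=1$, $s\le2$. There is $c_0=c_0(\kappa,s)>0$ such that, whenever \eqref{dim} holds, $z=D^{1/s}$ and $D\ge D_0(\kappa,s,K)$,
\[
\Sif(\A,z)\le\Big(\frac1{\sigma_\kappa(s)}-c_0\Big)XV(z)+\frac R{c_0}.
\]
\end{theorem}

By duality, the gain is achieved by actual sieve weights.

\begin{corollary}\label{weights}
Under the same hypotheses, there are real numbers $\lambda_d^+$, for $d\mid P(z)$ and $d\le D$, such that $|\lambda_d^+|\le3^{\omega(d)}/c_0$,
\[
\sum_{d\mid n}\lambda_d^+\ge1_{n=1}\quad(n\mid P(z)),\qquad\text{and}\qquad\sum_d\lambda_d^+g(d)\le\Big(\frac1{\sigma_\kappa(s)}-c_0\Big)V(z).
\]
\end{corollary}

The next result contrasts with the Brun--Titchmarsh inequality, whose constant $2$ is out of reach of any improvement based on the sieve axioms alone.

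\begin{corollary}\label{tuples}
For every $k\ge2$ there is $c_k>0$ with the following property. Let $f_1,\dots,f_k\in\mathbb Z[t]$ be distinct irreducible polynomials with positive leading coefficients. Suppose that $f=f_1\cdots f_k$ has $\nu_p<p$ roots modulo each prime $p$, and put $\mathfrak S=\prod_p(1-\nu_p/p)(1-1/p)^{-k}$. Then, for all $x\ge0$ and $y\ge y_0(f)$,
\[
\#\{x<n\le x+y:\ f_1(n),\dots,f_k(n)\text{ are all prime}\}\le(2^kk!-c_k)\,\mathfrak S\,\frac y{\log^ky}.
\]
\end{corollary}

There is also a consequence for lower bounds. Let $\beta_\kappa$ be the value of $s$ beyond which the Diamond--Halberstam--Richert sieve \cite{DH} gives a positive lower bound; thus $\beta_2=4.266\ldots$.

\begin{corollary}\label{limit}
Let $\kappa>1$ with $2\kappa\in\mathbb Z$. There are $s_0<\beta_\kappa$ and $c>0$ such that, for $z=D^{1/s_0}$ and $D\ge D_0(\kappa,K)$,
\[
\Sif(\A,z)\ge cXV(z)-\frac1c\sum_{d\le D,\ d\mid P(z)}4^{\omega(d)}|r_d|.
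\]
\end{corollary}

The proof is by contradiction, and gives no useful numerical values for these constants.

Here is the idea. If \eqref{selberg} were attained, Selberg's weight would vanish on almost every $n$ with a prime factor below $z$. When $n$ has a few very small prime factors, the weight is a signed count of the divisors of $n$ near $\sqrt D$. Two such divisors with a common factor have least common multiple below $D$, and the sieve axioms show that they do not cancel on average. So each divisor $d$ must be cancelled by a coprime divisor $d'$ (Section \ref{sec3}). In the parity example, $d'=n/d$.

In Section \ref{sec4} we compute how often a prime factor of $n$ divides neither $d$ nor $d'$. The answer is governed by $\sigma_\kappa''$, which vanishes identically on the relevant range only if $\kappa=1$ and $s\le2$. Otherwise the answer is either negative, or too large to be compatible with the relation $dd'\approx D$.

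\subsection{Relation to the previous literature}
For $\kappa\le1$, Rosser's sieve \cite{Iw} already competes with \eqref{selberg}, and for $\kappa=1$ it is optimal. The main content of Theorem \ref{main} is therefore the case $\kappa>1$. There the upper bound of \cite{DH} improves on \eqref{selberg} only beyond a threshold $\alpha_\kappa>\beta_\kappa$, and equals it for $s\le\alpha_\kappa$. The view of the general sieve as a linear program is due to Selberg \cite{Se91}. Brady \cite{Br} developed it and found further iteration rules.

Corollary \ref{tuples} with the constant $2^kk!+o(1)$ is classical; see \cite{BS} and \cite[Ch.~5]{HR}. For $x=0$, linear $f_i$ and small $k$, the Bombieri--Vinogradov theorem gives better constants. We know of no earlier improvement valid for all $k$, or uniformly in $x$. As for Corollary \ref{limit}, smaller sifting limits were already known for integers $\kappa\ge3$ \cite{Fr}, so its main interest lies in $\kappa=2$.

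Two ingredients of the proof have precedents. Granville, Koukoulopoulos and Maynard \cite{GKM} studied how sieve weights depend on the small prime factors of $n$, and how their moments are carried by integers with unusually many prime factors. The mean-square argument in Lemma \ref{switch} is in the spirit of Maier and Tenenbaum \cite{MT}.

\subsection{Notation}
Implied constants and the positive constants $c,C$ depend only on $\kappa$ and $s$, unless indicated, and may change from line to line. For a finite set $Q$ of positive reals, $u_Q$ is its sum and $|Q|$ its cardinality. For a union of intervals $I$, we put $\ell(I)=\int_Idu/u$. The \emph{size} of a prime $p$ is $\log p/\log D$, and we identify a set of primes with the set of their sizes.

\section{Proof of Theorem \ref{main}: an extremal sequence}

If $s<2$, then $\Sif(\A,z)\le\Sif(\A,\sqrt D)$ and $V(\sqrt D)/V(z)\to\sigma_\kappa(2)/\sigma_\kappa(s)$. So we may assume $s\ge2$. Put $b=1/s\le1/2$.

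\subsection{The Poisson model}\label{model}
Let $\Sigma(t)=\sigma_\kappa(2st)$ for $t>0$, let $\Sigma(t)=0$ for $t\le0$, and let $F=\Sigma'$. Then
\begin{equation}\label{dde}
tF(t)=\kappa\big(\Sigma(t)-\Sigma(t-b)\big).
\end{equation}
As is well known, $F$ is the density of the sum of the points of a Poisson process on $(0,b)$ with intensity $\kappa\,du/u$. It is positive and continuous on $(0,\infty)$, and $C^1$ there away from $b$. Its Laplace transform is $(e^\gamma b\lambda)^{-\kappa}\exp(-\kappa\int_b^\infty e^{-\lambda u}du/u)$. Expanding the exponential gives
\begin{equation}\label{conv}
\Sigma=c_1\big(t_+^\kappa+t_+^\kappa*\psi\big),
\end{equation}
where $c_1>0$, and $\psi$ vanishes below $b$ and is locally of bounded variation.

For a function $\Psi$ of finite subsets of $(0,b)$, write
\[
\int\Psi(Q)\,dQ=\sum_{r\ge0}\frac{\kappa^r}{r!}\int\Psi(\{u_1,\dots,u_r\})\frac{du_1}{u_1}\cdots\frac{du_r}{u_r}.
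\]
Summing over the ways of splitting $Q$ into disjoint labelled parts, and then integrating, is the same as integrating over the parts independently.

Let $I\subset[y,b)$ be a finite union of intervals, with $y>0$. Then $\int_{Q\subset I}x^{|Q|}dQ=e^{x\kappa\ell(I)}$. Under the probability measure $e^{-\kappa\ell(I)}dQ$ on subsets of $I$, the sum $u_Q$ has an atom at $0$ and a density $F_I$, with $tF_I(t)=\kappa\operatorname{Prob}(t-u_Q\in I)$. Hence $F_I(t)\le\kappa/t$, and $F_I$ vanishes below $y$. If $I$ consists of boundedly many intervals and its Lebesgue measure tends to $b$, then $u_Q$ converges in law to a variable with density $F$. The same formula then shows that $F_I\to F$ locally uniformly on $(0,\infty)$.

\subsection{Selberg's weight must vanish}
Suppose that the theorem is false for $(\kappa,s)$. For every $i$ there is then a counterexample with $c_0=1/i$, in which $D$ is as large as we please in terms of $i$ and $K$. We work along such a sequence of counterexamples, and $o(1)$ refers to this sequence. Comparison with \eqref{selberg} gives $R=o(XV(z))$ and $\Sif(\A,z)\sim XV(z)/\sigma_\kappa(s)$.

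Selberg's weights are
\[
\lambda_d=\frac{\mu(d)}{\prod_{p\mid d}(1-g(p))}\,\frac{G_d(\sqrt D/d)}{G_1(\sqrt D)},\qquad G_d(x)=\sum_{\substack{l<x,\ l\mid P(z)\\(l,d)=1}}\ \prod_{p\mid l}\frac{g(p)}{1-g(p)}.
\]
Put $\Theta(n)=\sum_{d\mid(n,P(z))}\lambda_d$. We use two standard facts \cite[Chs.~3 and 6]{HR}. The first is $\sum_n a_n\Theta(n)^2\le X/G_1(\sqrt D)+R$. The second is $V(z)G_1(D^t)=\Sigma(t)+o(1)$, uniformly for $t\le1/2$. Since $\Theta(n)=1$ when $(n,P(z))=1$, they give
\begin{equation}\label{vanish}
\sum_{(n,P(z))>1}a_n\Theta(n)^2=o(XV(z)).
\end{equation}
If all prime factors of $d<\sqrt D$ exceed a fixed power of $D$, then $\sum_{p\mid d}g(p)=o(1)$, and so
\begin{equation}\label{lambda}
\lambda_d=\mu(d)\,\frac{\Sigma(1/2-\log d/\log D)}{\Sigma(1/2)}+o(1).
\end{equation}

\subsection{Prescribing the smallest prime factors}
Let $L$ be a large integer, to be fixed in terms of $\kappa$ and $s$. Put
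\[
\delta=e^{-L},\quad\Delta=L^4\delta,\quad\Lambda=L^3,\quad\eps=\delta e^{-\Lambda},\quad N=\lfloor2\kappa\Lambda\rfloor,\quad j=\lceil\kappa\rceil+3,
\]
\[
\eta=\begin{cases}2^{-N}e^{-6\kappa L/5}&\text{if }\kappa>1,\\2^{-N}\eps^2&\text{if }\kappa\le1,\end{cases}\qquad M=2^N\eta\,\delta^{-\kappa}.
\]
Since $\log2-1/2>1/6$, in both cases
\begin{equation}\label{sizes}
2^N\eta\le M\le e^{-cL},\qquad\eta/\eps\ll e^{-N/6}.
\end{equation}

Let $\mathcal M$ be the set of products of $j$ distinct primes with sizes in $[\eta,\eta+\eta')$, and let $Z=XV(D^\eps)\sum_{m\in\mathcal M}g(m)$. We let $\eta'\to0$ along our sequence, so slowly that $R$ and the sum in \eqref{vanish} are both $o(Z)$. Define
\[
\E_0\Psi=\frac1Z\sum_{(n,P(D^\eps))\in\mathcal M}a_n\Psi(n).
\]
Thus $\E_0\Theta^2=o(1)$. Let $U=U(n)$ be the set of prime factors of $n$ with sizes in $[\eps,b)$. Our only other source of information on $\A$ is the following lemma.

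\begin{lemma}\label{count}
Let $\eps\le y\le b$ and $\rho\ge y/4$. Let $Y\subset[\eps,y)$ be a finite union of intervals, possibly empty. Let $\Psi$ be a Riemann integrable function of finite sets $Q\subset[\eps,b)$, vanishing unless $u_Q\le1-\rho$. Then
\[
\E_0\sum_{U\cap Y\subset Q\subset U}\Psi(Q)=e^{-\kappa\ell(Y)}\int\Big(\Psi(Q)+O\big(e^{-\rho/2y}|\Psi(Q)|\big)\Big)dQ+o(1).
\]
\end{lemma}

\begin{proof}
Fix $m\in\mathcal M$ and a set $Q$ of primes, with product $d_Q$. We must sift the multiples of $md_Q$ by those primes not dividing $md_Q$ whose size is below $\eps$ or lies in $Y$.

We use the fundamental lemma in the following form \cite{Iw}. For any set of primes below $w$ and any fixed $r\ge1/8$, there are upper and lower sieve weights of level $w^r$, bounded by $1$, whose main terms are $1+O_\kappa(e^{-r})+o(1)$ times the expected Euler product. Take $w=D^y$ and $r=\rho/2y$.

Since $m\le D^{\rho/2}$, all moduli are at most $D$. Each modulus arises from $O_L(1)$ pairs $(m,Q)$, so the remainders add up to $O_L(R)=o(Z)$. By \eqref{dim}, the Euler product is asymptotic to $V(D^\eps)e^{-\kappa\ell(Y)}$, and the sum over $Q$ with weight $g(d_Q)$ tends to the integral.
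\end{proof}

On these integers, $\Theta$ is essentially a sum over divisors near $\sqrt D$.

\begin{lemma}\label{kernel}
There are a constant $c_2>0$, a function $\phi$ supported on $[0,\Delta]$ and a function $\phi^*$ supported on $[\Delta,1/2]$ such that, for $(n,P(D^\eps))\in\mathcal M$,
\[
\Theta(n)=c_2\eta^\kappa\sum_{S\subset U,\ u_S\le1/2}\Big((-1)^{|S|}(\phi+\phi^*)(\tfrac12-u_S)+o(1)\Big).
\]
They satisfy
\[
|\phi(t)|\ll(1+t/\eta)^{-3},\quad\int\phi^2\asymp\eta,\quad\Big|\int\phi\Big|\ll\eta^2,\quad\|\phi^*\|_\infty\ll\eta,\quad\|\phi^*\|_1\ll\eta^2.
\]
\end{lemma}

\begin{proof}
Let $\phi_0(t)=\sum_{i=0}^j(-1)^i\binom ji(t/\eta-i)_+^\kappa$. Sum \eqref{lambda} over the divisors of $m=(n,P(D^\eps))$ and use \eqref{conv}. This gives the formula, with $\phi_0+\phi_0*\psi$ in place of $\phi+\phi^*$.

As $\phi_0$ is a $j$-th difference and $j\ge\kappa+3$, we have $|\phi_0(t)|\ll(1+t/\eta)^{-3}$ for $t\geq0$. Its primitive $\Phi_0$ is also a $j$-th difference, so $|\Phi_0(t)|\ll\eta(1+t/\eta)^{-2}$. Take $\phi=\phi_01_{[0,\Delta]}$, and $\phi^*=\phi_0-\phi+\Phi_0*d\psi$ on $[0,1/2]$. The bounds follow, since $\eta\le\Delta^2$.
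\end{proof}

From now on, $L$ being fixed, we omit terms $o(1)$ that can be absorbed into a positive bound depending on $L$.

\section{Proof of Theorem \ref{main}: pairing the divisors}\label{sec3}

\subsection{Setup}
Let $W=U\cap[\eps,\delta)$. We restrict to $|W|=N$, which is twice the usual number of primes in this range, and put
\[
\E\Psi=\varpi^{-1}\,\E_0\big[1_{|W|=N}\Psi\big],\qquad\varpi=e^{-\kappa\Lambda}\frac{(\kappa\Lambda)^N}{N!}\asymp2^{-N}e^{\kappa\Lambda}\Lambda^{-1/2}.
\]
Note that $u_W\le N\delta\le\Delta/4$. If $\Psi(B,W)$ vanishes unless $u_B\le1-\Delta$, then Lemma \ref{count} with $Y=[\eps,\delta)$ and $\rho=\Delta/2$ gives
\begin{equation}\label{full}
\E\sum_{B\subset U\setminus W}\Psi(B,W)=\mathbf E_W\int_{B\subset[\delta,b)}\Big(\Psi+O\big(e^{-L^4/4}|\Psi|\big)\Big)dB.
\end{equation}
On the right, $W$ consists of $N$ independent points with density $\varrho(v)=1/(\Lambda v)$ on $[\eps,\delta)$. There we regard subsets of $W$ as subsets of $\{1,\dots,N\}$, so that we may speak of the contribution of a given subset.

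By \S\ref{model}, the measure $dB$ has total mass $\ll\delta^{-\kappa}$. On nonempty $B$, the sum $u_B$ has a density. This density is $\ll\delta^{-\kappa-1}$ everywhere, and $\asymp\delta^{-\kappa}$ on $[1/4,1/2]$.

For $S\subset U$, write
\[
A=S\setminus W,\qquad T=S\cap W,\qquad\phi_S=(-1)^{|S|}\phi(\tfrac12-u_S),\qquad x_S=|\phi_S|,
\]
and likewise $A',T'$ for $S'$. If $x_S\ne0$, then $1/2-2\Delta\le u_A\le1/2$. For all $W$ and $T$ we have $\int x_S^2\,dA\asymp\delta^{-\kappa}\eta$. Hence
\begin{equation}\label{diag}
\E\sum_Sx_S^2\asymp M,\qquad\text{and each $T$ contributes $\asymp2^{-N}M$.}
\end{equation}

Put $\tau=10^{-3}$. Call $S$ \emph{balanced} if $|T|\ge(1/2-\tau)N$. Call it \emph{typical} if, in addition, $T$ meets each interval $[\delta^{i+1},\delta^i)$ with $1\le i\le L^2$. The unbalanced $T$ form a proportion $\ll e^{-c\Lambda}$ of all subsets. A random $T$ misses a given one of these intervals with probability $(1-L/2\Lambda)^N\ll e^{-\kappa L}$. Thus
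\begin{equation}\label{typ}
\E\sum_{S\text{ not typical}}x_S^2\ll e^{-cL}M.
\end{equation}

\subsection{Overlapping pairs}
We divide the pairs $S\ne S'$ with $S\cap S'\ne\emptyset$ and $x_Sx_{S'}\neq0$ into three types:
\[
\text{I: }A=A';\qquad\text{II: }A\ne A'\text{ and }u_{A\cap A'}\ge\Delta;\qquad\text{III: }u_{A\cap A'}<\Delta.
\]
Formula \eqref{full}, with $B=A\cup A'$, applies to types I and II.

\begin{lemma}\label{pairs}
In the sum $\E\sum x_Sx_{S'}$:
\begin{enumerate}
\item[(i)] pairs of type I contribute $\ll2^{-N}e^{-cL}M$ for each $T$;
\item[(ii)] pairs of type II contribute $\ll\delta^{-C}\eta^2$ for each $(T,T')$;
\item[(iii)] pairs of type III contribute $\ll e^{-cL}M$ in all;
\item[(iv)] pairs of type III with $S,S'$ unbalanced, $T,T'$ nonempty and $\max T=\max T'$ contribute $\ll e^{-c\Lambda}M$ in all.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A given $(T,T')$ contributes $\ll\delta^{-\kappa}\eta^2$ times the supremum of the density of $u_T-u_{T'}$. This supremum is at most $1/\eps$. That suffices if $\kappa\le1$, since then $2^N\eta/\eps=\eps$.

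Let $\kappa>1$. Split according to the index carrying the largest point of $T\triangle T'$, and condition on the other points. The sum of the suprema over $T'\ne T$ is then at most $(N/\Lambda)2^{N-1}\mathbf E(1/v^*)$. Here $v^*$ is the largest point in a uniformly random subset of $N-1$ of the points, and $v^*=\eps$ if that subset is empty. For $0\le x\le\Lambda$,
\[
\operatorname{Prob}(v^*\le\delta e^{-x})=(1-x/2\Lambda)^{N-1}\ll e^{-\kappa x}.
\]
Hence $\mathbf E(1/v^*)\ll1/\delta$. The claim follows because $2^N\eta/\delta\le e^{-L/5}$.

(ii) Integrate independently over $A\cap A'$, $A\setminus A'$ and $A'\setminus A$. The first set is nonempty, and so is at least one of the others. Therefore $(u_A,u_{A'})$ has a joint density $\ll\delta^{-C}$. Now use $\|\phi\|_1\ll\eta$.

(iii) Here \eqref{full} is not available. Let $v_0$ be the largest of the numbers $\eps e^i$, $0\le i\le\Lambda$, such that $S\cap S'$ has a point $\ge v_0$. Fix $v_0$, and put
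\[
y=\max(\eps,v_0/L^4),\qquad Y=[\eps,y),\qquad Q=S\cup S'\cup(U\cap Y).
\]
Since $|W|=N$, we have $u_{U\cap Y}\le v_0/2$, and so $u_Q\le1-v_0/2$. Insert the factor $2^{N-|Q\cap W|}\ge1$, replace the condition $|W|=N$ by $|Q\cap W|\le N$, and apply Lemma \ref{count} with $\rho=v_0/2$. We bound the resulting integral range by range.
\begin{itemize}
\item Given the rest, $A\setminus A'$ and $A'\setminus A$ each have sum at least $1/2-3\Delta$. Integrating $x_Sx_{S'}$ over them gives $\ll(\delta^{-\kappa}\eta)^2$.
\item The set $A\cap A'$ lies in $[\delta,\Delta)$, and gives a factor $L^{O(1)}$. So do the points in $[y,ev_0)\cap[\eps,\delta)$.
\item A point in $[ev_0,\delta)$ lies in exactly one of $S,S'$, and has weight $1/2$. These points give $e^{\kappa\ell([ev_0,\delta))}$.
\item A point in $Y$ has four possible states, each of weight $1/2$. With the factor $e^{-\kappa\ell(Y)}$ from the lemma, these points give $e^{\kappa\ell(Y)}$.
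\end{itemize}
The last two factors have product at most $e^{\kappa\Lambda}$. Summing over $v_0$, we obtain
\[
\ll L^{O(1)}\varpi^{-1}2^Ne^{\kappa\Lambda}\delta^{-2\kappa}\eta^2=L^{O(1)}M^2\ll e^{-cL}M.
\]

(iv) Repeat this argument. Now $T\cup T'$ has no point in $[ev_0,\delta)$. For $0<\zeta<1$ we may also insert the factor $\zeta^{|T|+|T'|-(1-2\tau)N}\ge1$. For $\zeta$ near $1$, this replaces $e^{\kappa\Lambda}$ by $e^{\kappa\Lambda\chi(\zeta)}$, where
\[
\chi(\zeta)=\tfrac12(1+\zeta)^2-1-2(1-2\tau)\log\zeta.
\]
Since $\chi(1)=1$ and $\chi'(1)=4\tau>0$, we can choose $\zeta<1$ with $\chi(\zeta)<1$.
\end{proof}

Pairs of type II are not negligible in absolute value, but their signs cancel.

\begin{lemma}\label{cancel}
We have
\[
\Big|\E\sum_{\substack{S\text{ typical}\\(S,S')\text{ of type II}}}\phi_S\phi_{S'}\Big|+\E\sum_{S,S'}x_S\,|\phi^*(\tfrac12-u_{S'})|\ll e^{-c\Lambda}M.
\]
\end{lemma}

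\begin{proof}
Apply \eqref{full} to the first sum. By Lemma \ref{pairs}(ii) and \eqref{sizes}, the error term is acceptable, and so are the $3^N$ pairs with $T'\subset T$. For any other $(T,T')$, integrate first over a point of $T'\setminus T$. This affects neither $S$ nor the type, and it replaces the second $\phi$ by $\phi*\varrho$. We have
\[
\|\phi*\varrho\|_1\le\Big|\int\phi\Big|+\operatorname{Var}(\varrho)\int t|\phi(t)|\,dt\ll\eta^2/\eps.
\]
As in Lemma \ref{pairs}(ii), these pairs contribute $\ll4^N\delta^{-C}\eta^3/\eps$, which is acceptable by \eqref{sizes}.

In the second sum $u_{S'}\le1/2-\Delta$, so \eqref{full} applies again. If $T'\subset T$, use $|\phi^*|\ll\eta$. Otherwise average over a point of $T'\setminus T$, and use $\|\,|\phi^*|*\varrho\|_\infty\ll\eta^2/\eps$. The remaining integral of $x_S$ over $A$ and $A'$ is $\ll\delta^{-C}\eta$. The total is $\ll\delta^{-C}(3^N\eta^2+4^N\eta^3/\eps)$.
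\end{proof}

\subsection{Unbalanced sets}
Put $\mathcal N=\sum_{S:\,T\ne\emptyset}x_S$.

\begin{lemma}\label{unbal}
We have $\E\mathcal N^2\ll\delta^{-C}M$, and
\[
\E\sum_{S\text{ typical}}\ \sum_{S'\text{ unbalanced}}x_Sx_{S'}\ll e^{-cL^2}M.
\]
\end{lemma}

\begin{proof}
There are only $N$ possible values of $\max T$. By Cauchy--Schwarz,
\[
\mathcal N^2\le N\sum_{\max T=\max T'}x_Sx_{S'}.
\]
The first claim follows from \eqref{diag} and Lemma \ref{pairs}(i)--(iii). Let $\mathcal N'$ be the part of $\mathcal N$ coming from unbalanced sets. The same argument, with (iv) in place of (iii), gives $\E\mathcal N'^2\ll e^{-c\Lambda}M$. Hence $\E\mathcal N\mathcal N'\ll e^{-c\Lambda}M$.

It remains to treat $T'=\emptyset$. Let $Y=[\eps,\delta^3)$ and $W_0=U\cap Y$. For typical $S$, put $v=\max T\ge\delta^2$ and $S_1=S\setminus(W_0\cup\{v\})$. Then $u_{S_1}\le1/2-\delta^2$.

Since $S$ is typical, $W_0$ contains a point of $[\delta^{i+1},\delta^i)$ for each odd $i$ with $3\le i\le L^2$. There are at least $L^2/3$ such points, and their subset sums are $\eps/2$ apart. By the decay of $\phi$, uniformly in $t$,
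\[
\sum_{T_0\subset W_0}|\phi(t-u_{T_0})|\ll2^{|W_0|-L^2/3}.
\]
There are at most $N$ choices for $v$. So the terms with $T'=\emptyset$ add up to
\[
\ll N2^{-L^2/3}\sum_{S_1,S'}2^{|W_0|}x_{S'}.
\]
The set $Q=S_1\cup S'\cup W_0$ has $u_Q\le1-\delta^2/2$. By Lemma \ref{count}, the contribution to $\E$ is
\[
\ll\varpi^{-1}N2^{-L^2/3}e^{\kappa\Lambda}\delta^{-C}\eta\ll e^{-cL^2}M.\qedhere
\]
\end{proof}

\subsection{The pairing}
Call $S$ and $S'$ \emph{partners} if they are disjoint and balanced, and $x_Sx_{S'}>0$. Let $y_S$ be the sum of $x_{S'}$ over the partners $S'$ of $S$.

\begin{proposition}\label{pairing}
We have $\displaystyle\E\sum_S|x_Sy_S-x_S^2|\ll e^{-cL}M$.
\end{proposition}

\begin{proof}
Let $\mathcal X=\sum_{S\text{ typical}}\phi_S$, so that $|\mathcal X|\le\mathcal N$. Since $\E\Theta^2=o(1)$, Lemma \ref{unbal} and Cauchy--Schwarz give $\E\mathcal X\Theta=o(1)$.

Insert Lemma \ref{kernel}. Its error terms contribute $o(1)$. Indeed, $\mathcal N\ll2^N\#\{A\subset U:u_A\le1/2-\eps\}$, so Lemma \ref{count} with $Y=\emptyset$ and $y=\rho=\eps$ shows that
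\[
\E\big[\mathcal N\cdot\#\{S'\subset U:u_{S'}\le1/2\}\big]=O_L(1).
\]
Lemmas \ref{pairs}, \ref{cancel} and \ref{unbal} dispose of all the other terms, except those in which $S'=S$ or $S'$ is a partner of $S$. With \eqref{typ}, we get
\begin{equation}\label{lower}
\E\sum_Sx_Sy_S\ge\E\sum_Sx_S^2-O(e^{-cL}M).
\end{equation}

We now show that this is almost a case of equality. Call two distinct balanced sets $S,S''$ \emph{close} if $|T\triangle T''|\le4\tau N$. Let $z_S$ be $x_S$ plus the sum of $x_{S''}$ over all $S''$ close to $S$. Close sets overlap, and for each $T$ there are at most $e^{0.03N}$ choices of $T''$. Since $\eta\le2^{-N}$, Lemma \ref{pairs}(i)--(iii) gives
\begin{equation}\label{close}
\E\sum_Sx_S(z_S-x_S)\ll e^{-cL}M.
\end{equation}
Two distinct partners of the same set are close. Hence $y_{S'}\le z_S$ whenever $S$ and $S'$ are partners. Summing over ordered pairs of partners and using symmetry, we find
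\[
\sum_S\frac{x_Sy_S^2}{z_S}\le\sum_{(S,S')}x_Sx_{S'}\frac{y_S}{y_{S'}}=\sum_{(S,S')}x_Sx_{S'}\frac{y_{S'}}{y_S}\le\sum_Sx_Sz_S.
\]
Together with \eqref{lower} and \eqref{close}, this gives
\[
\E\sum_S\frac{x_S(y_S-z_S)^2}{z_S}\le2\,\E\sum_Sx_S(z_S-y_S)\ll e^{-cL}M.
\]
The proposition follows from Cauchy--Schwarz, \eqref{diag} and \eqref{close}.
\end{proof}

\section{Proof of Theorem \ref{main}: conclusion}\label{sec4}

\subsection{Choice of a test configuration}
By \eqref{dde},
\[
tF'(t)=(\kappa-1)F(t)-\kappa F(t-b)\qquad(t>0,\ t\ne b).
\]
We claim that there is $t_0\in(3/8,1/2)$, $t_0\ne b$, such that
\[
\theta=F'(t_0)/F(t_0)\ne0,\qquad\text{with $\theta<0$ if $\kappa\le1$.}
\]
If $\kappa<1$, any $t_0$ works. If $\kappa=1$, then $b<1/2$ by hypothesis, and we take $t_0>b$. Let $\kappa>1$. If $F$ were a positive constant on an interval, it would be a positive constant on the translate of that interval by $-b$. Repeating this, we would reach negative $t$, where $F=0$. This proves the claim, which is our only use of the hypothesis on $(\kappa,s)$.

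Let $\nu=1-2t_0\in(0,1/4)$ and $q=10^4$. Let $k$ be a large integer and $u=\nu/k$. We take $L$ large in terms of $k$. We write $o_L(1)$ for a quantity tending to $0$ as $L\to\infty$ with $k$ fixed. We write $o_k(1)$ for a quantity tending to $0$ as $k\to\infty$, provided that $L$ is large enough in terms of $k$. Put
\[
h=e^{-\sqrt L},\qquad y=L^{-2},\qquad N_1=\lfloor2\kappa\log(y/\delta)\rfloor,\qquad J=[u,u+h),\qquad J'=[qu,qu+h).
\]

Let $\mathcal E$ be the event that $U$ has exactly $N_1$ points in $[\delta,y)$, exactly $k$ points in $J$, and exactly one point in $J'$. On $\mathcal E$, let $W_1=U\cap[\eps,y)$ and $H=U\cap J$, and let $w$ be the point in $J'$. Then $u_{W_1}\ll1/L$. For $S\subset U$, put
\[
B=S\setminus(W_1\cup H\cup\{w\}),\qquad i=|S\cap H|,\qquad\iota=1_{w\in S}.
\]
If $x_S\ne0$, then $1/8\le u_B\le1/2$.

We may apply Lemma \ref{count} to $Q=B\cup W_1\cup H\cup\{w\}$, with $Y=[\eps,y)\cup J\cup J'\subset[\eps,2qu)$ and $\rho=1/8$. Up to a relative error $O(e^{-c/u})$, it yields the following model. The points of $W_1$, $H$ and $\{w\}$ are independent and log-uniform in their respective ranges. Independently of them, $u_B$ has a density proportional to $F+o_L(1)$ on $[1/8,1/2]$, by \S\ref{model}. In particular, Stirling's formula gives
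\begin{equation}\label{mass}
\E\,1_{\mathcal E}\sum_Sx_S^2\gg_kh^{k+1}L^{-1/2}M.
\end{equation}
This is much larger than the error in Proposition \ref{pairing}.

Let $\PP$ be the probability measure on triples $(n,S,S')$, with $S,S'$ partners, obtained by normalizing the weight $1_{\mathcal E}\,x_Sx_{S'}$ under $\E$. It is symmetric in $S$ and $S'$. By Proposition \ref{pairing} and \eqref{mass}, its marginal on $(n,S)$ is within $o_L(1)$, in total variation, of the normalized weight $1_{\mathcal E}\,x_S^2$. We use this fact without further comment. It shows that the law of $(i,\iota)$ is proportional to
\begin{equation}\label{law}
\binom ki F\big(\tfrac12-(i+q\iota)u\big),
\end{equation}
up to an error $O(e^{-c/u})+o_L(1)$ in total variation.

\subsection{The primes left out by a pair}
Partners are disjoint and $\PP$ is symmetric. Hence
\[
\PP(w\notin S\cup S')=\PP(\iota=0)-\PP(\iota=1),
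\]
and the mean of $|H\setminus(S\cup S')|$ equals the mean of $k-2i$.

For binomial $i$, the quantity $1/2-iu$ concentrates at $t_0$, with exponentially small tails, and $F$ is $C^1$ near $t_0$. Also, for any numbers $F_i$,
\[
\sum_i(k-2i)\binom kiF_i=k\sum_i\binom{k-1}i(F_i-F_{i+1}).
\]
Therefore \eqref{law} gives
\begin{equation}\label{omit}
\PP(w\notin S\cup S')=\Big(\frac{q\theta}2+o_k(1)\Big)u,\qquad\int\frac{|H\setminus(S\cup S')|}k\,d\PP=\Big(\frac\theta2+o_k(1)\Big)u.
\end{equation}
If $\theta<0$, this is already a contradiction. So we may assume that $\theta>0$, and hence $\kappa>1$. We will show that the first quantity in \eqref{omit} cannot be so much larger than the second.

\subsection{Rigidity of the union}
Call $U_1\subset U$ \emph{complete} if $|u_{U_1}-1|\le2L\eta$ and $|W\setminus U_1|\le2\tau N$. Call $U$ \emph{exceptional} if it has two distinct complete subsets $U_1,U_2$ with $u_{U_1\cap U_2}\ge1/2+\nu/10$.

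\begin{lemma}\label{rigid}
We have $\PP(U\text{ is exceptional})=o_L(1)$.
\end{lemma}

\begin{proof}
The sets $B_1=U_1\setminus U_2$ and $B_2=U_2\setminus U_1$ are disjoint and not both empty. They satisfy
\[
u_{B_1}+u_{B_2}\le1-\nu/6,\qquad|u_{B_1}-u_{B_2}|\le4L\eta,\qquad|B_1\cap W|,\ |B_2\cap W|\le2\tau N.
\]
So we can count them by \eqref{full}. There are at most $e^{0.03N}$ choices for $(B_1\cap W,B_2\cap W)$. For each choice, $u_{B_1}-u_{B_2}$ has a density $\ll\delta^{-C}/\eps$. By \eqref{sizes}, $\E1_{U\text{ exceptional}}\ll e^{-c\Lambda}$.

Since $x_S\ll1$, Cauchy--Schwarz and Lemma \ref{unbal} now give
\[
\E\,1_{U\text{ exceptional}}\sum_{S\text{ balanced}}x_S^2\ll e^{-c\Lambda}.
\]
This is negligible compared with \eqref{mass}, because $M=e^{-\kappa L/5}$.
\end{proof}

\subsection{Exchanging $w$ for $q$ smaller primes}
The next lemma says that the points of $W_1$ can make up for a small change in $u_S$.

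\begin{lemma}\label{switch}
Let $\mathcal F$ be any set of pairs $(n,B)$, and let $|i_0-k/2|\le k/q$. Then
\[
\PP\big((n,B)\in\mathcal F,\ \iota=0,\ i=i_0\big)\le e^5\,\PP\big((n,B)\in\mathcal F,\ \iota=1,\ i=i_0-q\big)+o_L(1).
\]
\end{lemma}

\begin{proof}
Consider the probability density
\[
f(t)=2^{-|W_1|}\|\phi\|_2^{-2}\sum_{T\subset W_1}\phi(t-u_T)^2,
\]
which is supported in $[0,1]$. We first show that, in the model,
\begin{equation}\label{smooth}
\mathbf E\|f(\cdot+h')-f\|_1=o_L(1)\qquad\text{uniformly for }|h'|\le(k+1)h.
\end{equation}
By Cauchy--Schwarz and Plancherel, it suffices to prove that
\begin{equation}\label{fourier}
\int\min(1,|h'\xi|)^2\,|\widehat\varphi(\xi)|^2\ \mathbf E\prod_{v\in W_1}\cos^2(\xi v/2)\,d\xi=o_L(1),
\end{equation}
where $\varphi=\phi^2/\|\phi\|_2^2$. We have $|\widehat\varphi|\le1$ and $\int|\widehat\varphi|^2\ll1/\eta$.

Let $v$ be log-uniform on $[v_1,v_2)$, and let $l=\log(v_2/v_1)$. Then
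\[
\mathbf E\cos^2(\xi v/2)=1-\frac{x+O(1)}{2l},\qquad x=\min\big(l,\log^+(v_2|\xi|)\big).
\]
For a product over $\lfloor2\kappa l\rfloor$ independent such points, the expectation is $\ll e^{-\kappa x}$. If $x=l$, it is $\ll2^{-2\kappa l}$. Applying this to $[\eps,\delta)$ and $[\delta,y)$, we see that the expectation in \eqref{fourier} is
\[
\ll\begin{cases}(1+y|\xi|)^{-\kappa}&\text{if }|\xi|\le1/\delta,\\2^{-N_1}(\delta|\xi|)^{-\kappa}&\text{if }1/\delta<|\xi|\le1/\eps,\\2^{-N_1-N}&\text{if }|\xi|>1/\eps.\end{cases}
\]
Recall that $\kappa>1$. Splitting at $|\xi|=h^{-1/2}$, the first range contributes $\ll k^2h^{1/2}+y^{-\kappa}h^{(\kappa-1)/2}$. The second contributes $\ll2^{-N_1}e^L$, and the third $\ll2^{-N_1}e^{6\kappa L/5}$. All of these tend to $0$, since $N_1\sim2\kappa L$ and $2\log2>6/5$. This proves \eqref{smooth}.

For given $n,B,i,\iota$, the sum of $x_S^2$ equals a fixed constant times
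\[
\sum_{H'\subset H,\ |H'|=i}f\big(\tfrac12-u_B-u_{H'}-\iota w\big).
\]
Replace each argument by $\frac12-u_B-(i+q\iota)u$. In the model, $u_B$ has bounded density and is independent of $W_1$, $H$ and $w$. So, by \eqref{smooth} and Lemma \ref{count} applied to the absolute value of the difference, the normalized weights change by $o_L(1)$ in total.

After this replacement, for every $(n,B)$, the weights of $(i,\iota)=(i_0,0)$ and $(i_0-q,1)$ are in the ratio
\[
\binom k{i_0}\Big/\binom k{i_0-q}\le\Big(\frac{k-i_0+q}{i_0-q}\Big)^q\le e^5,
\]
provided that $k$ is large.
\end{proof}

\subsection{The contradiction}
Call a triple $(n,S,S')$ \emph{regular} if $U$ is not exceptional, $u_S,u_{S'}\ge1/2-L\eta$, and $|H\setminus(S\cup S')|\le k/10$. By Lemma \ref{rigid}, the decay of $\phi$, and Markov's inequality applied to \eqref{omit},
\begin{equation}\label{irr}
\PP(\text{not regular})\le6\theta u
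\end{equation}
for large $k$. For a regular triple, $S\cup S'$ is complete.

Let $\mathcal F$ be the set of pairs $(n,B)$ that arise from a regular triple $(n,S_1,S_1')$ with $|i-k/2|\le k/q$ and $w\notin S_1\cup S_1'$. For such a pair,
\[
u_B\ge\tfrac12-0.6\,\nu-o_L(1).
\]
Let $(n,S_2,S_2')$ be any regular triple with the same $n$ and $B$. The complete sets $S_1\cup S_1'$ and $S_2\cup S_2'$ share $B$ and at least $0.8k$ points of $H$. Their intersection therefore has sum at least $1/2+0.2\,\nu-o_L(1)$. As $U$ is not exceptional, the two sets are equal. In particular, $w\notin S_2$.

Thus no triple with $(n,B)\in\mathcal F$ and $\iota=1$ is regular. By \eqref{law}, $\PP(|i-k/2|>k/q)=o_k(1)\,u$. Lemma \ref{switch} and \eqref{irr} now give
\begin{align*}
\PP(w\notin S\cup S')&\le\PP(\text{not regular})+\PP\big((n,B)\in\mathcal F,\ \iota=0,\ |i-k/2|\le k/q\big)+o_k(1)\,u\\
&\le(1+e^5)\,\PP(\text{not regular})+o_k(1)\,u\le1000\,\theta u.
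\end{align*}
But by \eqref{omit}, the left side is $(5000\,\theta+o_k(1))u$. Choosing $k$ large, and then $L$ large, we reach a contradiction. This proves Theorem \ref{main}.\qed

\section{Proofs of the corollaries}

\subsection{Proof of Corollary \ref{weights}}
Consider the simplex of non-negative vectors $((a_n)_{n\mid P(z)},X)$ with $X+\sum a_n=1$, and the box $|\lambda_d^+|\le3^{\omega(d)}/c_0$. The expression
\[
a_1-\Big(\frac1{\sigma_\kappa(s)}-c_0\Big)XV(z)-\sum_{d\le D,\ d\mid P(z)}\lambda_d^+r_d
\]
is affine on each of them. By Theorem \ref{main}, its minimum over the box is at most $0$ at every point of the simplex. By the minimax theorem, a single choice of $\lambda^+$ makes it at most $0$ on the whole simplex. Evaluating at the vertices gives the stated inequalities.\qed

\subsection{Proof of Corollary \ref{tuples}}
Sift the values $f(n)$, $x<n\le x+y$, with $X=y$ and $g(p)=\nu_p/p$. Condition \eqref{dim} holds with $\kappa=k$, by the prime ideal theorem, and $|r_d|\ll(\deg f)^{\omega(d)}$. Take $z=\sqrt D$ and $D=y/(\log y)^{C}$, with $C$ large in terms of $f$. Then $R=o(y/\log^ky)$ and $V(z)\sim\mathfrak S\,2^ke^{-\gamma k}/\log^ky$. Also $1/\sigma_k(2)=e^{\gamma k}k!$. Only $O_f(z)$ integers $n$ have $|f_i(n)|<z$ for some $i$. So Theorem \ref{main} gives the result, with $c_k=2^{k-1}e^{-\gamma k}c_0(k,2)$.\qed

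\subsection{Proof of Corollary \ref{limit}}
Write $\beta=\beta_\kappa>2$. By \cite[Thms.~6.1 and 9.1]{DH}, the lower-bound sieve holds with main term $(f_\kappa(s)+o(1))XV(z)$ and with a remainder of the stated form. Since $\alpha_\kappa>\beta$, the function $f_\kappa$ satisfies
\[
(\beta+1)^\kappa f_\kappa(\beta+1)=\kappa\int_\beta^{\beta+1}\frac{t^{\kappa-1}}{\sigma_\kappa(t-1)}\,dt.
\]
Let $s_0$ be slightly less than $\beta$, let $w=D^{1/(\beta+1)}$, and let $\A_p$ be the subsequence of multiples of $p$. Buchstab's identity reads
\[
\Sif(\A,z)=\Sif(\A,w)-\sum_{w\le p<z}\Sif(\A_p,p).
\]
Apply the lower bound to the first term, and \eqref{selberg} with level $D/p$ to the others. The main terms add up to
\[
\Big(o(1)-\kappa s_0^{-\kappa}\int_{s_0}^\beta\frac{t^{\kappa-1}}{\sigma_\kappa(t-1)}\,dt\Big)XV(z),
\]
and the integral tends to $0$ as $s_0\to\beta$.

Now let $s_1=\beta-1/2$. When $\log(D/p)/\log p$ lies in a short fixed interval with right endpoint $s_1$, use instead the inequality $\Sif(\A_p,p)\le\Sif(\A_p,(D/p)^{1/s_1})$ and Theorem \ref{main}. If the interval is short enough, this saves $\gg g(p)XV(p)$ for each such $p$. The total saving is $\gg XV(z)$, uniformly for $s_0$ near $\beta$. The remainders from the sequences $\A_p$ add up to $O(R)$, and the result follows.\qed

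\section{Concluding remarks}

\subsection{The size of the gain}
The proof detects the loss in Selberg's sieve on integers with very many prime factors. Any value of $c_0$ extracted from it would be extremely small. It would be interesting to find explicit weights that lower the constant $8$ for twin primes in arbitrary intervals by a visible amount.

\subsection{Future directions}
Theorem \ref{main} does not identify the optimal upper-bound sieve for any $\kappa>1$. It shows that the optimum is not Selberg's, and that there is no analogue of the parity example attaining $2^kk!$. The argument starts from the fact that an extremal sequence must live on the zeros of the sieve weight. The same holds for lower-bound sieves, and one may ask whether Selberg's $\Lambda^2\Lambda^-$ sieve can be improved in this way.

\begin{thebibliography}{CCHM}

\bibitem[AO]{AO} N.~C. Ankeny and H.~Onishi, \emph{The general sieve}, Acta Arith. 10 (1964), 31--62.

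\bibitem[BS]{BS} P.~T. Bateman and R.~M. Stemmler, \emph{Waring's problem for algebraic number fields and primes of the form $(p^r-1)/(p^d-1)$}, Illinois J. Math. 6 (1962), 142--156.

\bibitem[Br]{Br} Z.~Brady, \emph{Sieves and iteration rules}, Ph.D. thesis, Stanford University, 2017.

\bibitem[CCHM]{CCHM} E.~Carneiro, A.~Chirre, H.~A. Helfgott and J.~Mej\'ia-Cordero, \emph{Optimality for the two-parameter quadratic sieve}, Acta Arith. 203 (2022).

\bibitem[DH]{DH} H.~G. Diamond and H.~Halberstam, with W.~F. Galway, \emph{A higher-dimensional sieve method}, Cambridge Tracts in Math. 177, Cambridge Univ. Press, 2008.

\bibitem[Fr]{Fr} C.~S. Franze, \emph{Sifting limits for the $\Lambda^2\Lambda^-$ sieve}, J. Number Theory 131 (2011), 1962--1982.

\bibitem[GKM]{GKM} A.~Granville, D.~Koukoulopoulos and J.~Maynard, \emph{Sieve weights and their smoothings}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 1089--1177.

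\bibitem[HR]{HR} H.~Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem[Iw]{Iw} H.~Iwaniec, \emph{Rosser's sieve}, Acta Arith. 36 (1980), 171--202.

\bibitem[MT]{MT} H.~Maier and G.~Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. 76 (1984), 121--128.

\bibitem[Se47]{Se47} A.~Selberg, \emph{On an elementary method in the theory of primes}, Norske Vid. Selsk. Forh., Trondhjem 19 (1947), 64--67.

\bibitem[Se91]{Se91} A.~Selberg, \emph{Lectures on sieves}, in Collected papers, Vol.~II, Springer, 1991, 65--247.

\end{thebibliography}

\end{document}
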